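\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{tikz}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matH}{\mathbb{H}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}
\title{Geometric boundaries with arbitrary $\eta$-invariant}
\author{Claude}
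\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, for all $k\geq1$, every integer is the $\eta$-invariant of a closed (connected, arithmetic) hyperbolic $(4k-1)$-manifold that bounds geometrically. Integrality, found by Long and Reid, is therefore the only restriction on this invariant for a geometric boundary. The hyperbolic $4k$-manifolds that we build realise all signatures, and their volume is linear in the signature.
\end{abstract}

\section{Introduction}

A closed, connected, oriented hyperbolic manifold \emph{bounds geometrically} if it is isometric to the whole boundary of a compact oriented hyperbolic manifold with totally geodesic boundary. In what follows, the boundary of a hyperbolic manifold is always totally geodesic, and homology has real coefficients.

In dimension $4k-1$, an obstruction to bounding geometrically comes from the $\eta$-invariant of the signature operator. Long and Reid \cite{LR1} observed that, for a compact oriented hyperbolic $4k$-manifold $X$, the Atiyah--Patodi--Singer formula \cite{APS} for the signature reduces to
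\begin{equation}\label{eq:LR}
\sigma(X)=-\eta(\partial X).
\end{equation}
Indeed, a conformal change makes the metric a product near $\partial X$, and the Pontryagin forms of a conformally flat metric vanish \cite{CS}. So the $\eta$-invariant of a geometric boundary is an integer, and they deduced that many closed hyperbolic $3$-manifolds do not bound geometrically.

Let us turn to the manifolds that do bound. The first closed three-dimensional example is due to Ratcliffe and Tschantz \cite{RT}. Long and Reid \cite{LR2} then found examples in all dimensions, and many more were obtained by arithmetic methods \cite{KRS,CK} and by colouring right-angled polytopes \cite{KMT,FKR}. These constructions exploit a symmetry of the boundary: typically it is an orientation double cover, or it carries an action of a group generated by reflections. In both cases it has an orientation-reversing isometry, and its $\eta$-invariant is zero.

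It is thus natural to ask which integers occur in \eqref{eq:LR}. When $X$ is closed, only zero does. For \emph{cusped} hyperbolic $4$-manifolds, whose signature is determined by the flat cusp sections, Kolpakov, Riolo and Tschantz \cite{KRT} showed that every integer occurs. For compact manifolds with connected boundary, we know of no earlier example with non-zero signature, in any dimension. We answer the question completely:

\begin{teo}\label{teo:eta}
For every $k\geq1$ and $m\in\matZ$, there are infinitely many closed hyperbolic $(4k-1)$-manifolds that bound geometrically and have $\eta$-invariant $m$.

They can be found in any commensurability class of arithmetic hyperbolic $(4k-1)$-manifolds of simplest type whose field of definition is not $\matQ$.
\end{teo}

For $k\geq2$, the condition on the field just says that the manifolds in the class are closed. Note that the theorem concerns the values of $\eta$: we do not claim that a given manifold with integral $\eta$-invariant bounds geometrically.

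Our $4k$-manifolds are assembled from copies of a single piece, so we also control their volume.

\begin{teo}\label{teo:signature}
For every $k\geq1$ there is a constant $C$ such that each $m\in\matZ$ is the signature of a compact, connected, oriented hyperbolic $4k$-manifold $\calX$ with non-empty connected boundary and
$$\Vol(\calX)\leq C(|m|+1).$$
\end{teo}

Linear growth is optimal, since $\calX$ is a retract of its double and the Betti numbers of the latter are at most linear in its volume \cite{BGS}. This double is a closed hyperbolic manifold, split by a connected totally geodesic hypersurface into two halves of signature $m$ and $-m$.

The proof has two steps. We first build a hyperbolic $(4k-1)$-manifold with boundary $\calN$, in which the middle homology of two of the boundary components satisfies exactly one linear relation. We glue copies of $\calN$ according to a permutation $\pi$, and get a closed manifold $\calS_\pi$ whose $\eta$-invariant can be read from $\pi$. This computation is an instance of Wall's non-additivity of the signature \cite{Wall}, and is close to the work of Meyerhoff and Ruberman \cite{MeRu} on mutations of $3$-manifolds.

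We then show that, when $\pi$ is even, $\calS_\pi$ and some copies of the double of $\calN$ together bound a hyperbolic manifold. To do so, we cut and paste along four hypersurfaces that share a submanifold of codimension two, a kind of configuration that goes back to Gromov and Thurston \cite{GT}. In both steps, the building blocks are provided by the virtual retractions of Bergeron, Haglund and Wise \cite{BHW}.

Here is the plan. In Section \ref{sec:books} we embed prescribed unions of totally geodesic submanifolds in closed arithmetic manifolds. Section \ref{sec:eta} contains the definition of $\calS_\pi$ and the computation of its $\eta$-invariant. Theorems \ref{teo:eta} and \ref{teo:signature} are proved in Section \ref{sec:bounding}.

\section{Books of geodesic submanifolds}\label{sec:books}

We start by fixing an arithmetic lattice and some subspaces of hyperbolic space. We then prove an embedding result, from which all our building blocks will come.

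\subsection{The lattice}\label{sec:lattice}

We set once and for all
$$n=4k,\qquad p=2k-1,$$
so that $n-2=2p$ and $p$ is odd. Let $F\subset\matR$ be a totally real number field other than $\matQ$, and let
$$q=-a_0x_0^2+a_1x_1^2+\ldots+a_{n-1}x_{n-1}^2+x_n^2$$
be a quadratic form with positive $a_i\in F$, all of whose non-trivial Galois conjugates are positive definite. We identify $\matH^n$ with one sheet of $\{q=-1\}$, and put
$$\matH^{n-1}=\{x_n=0\},\qquad\matH^{n-2}=\{x_{n-1}=x_n=0\}.$$
The isometries of $\matH^n$ given by matrices over the ring of integers of $F$ form a cocompact lattice $\Gamma_0$. The stabiliser of $\matH^{n-1}$ in $\Gamma_0$ acts on $\matH^{n-1}$ as an arithmetic lattice of \emph{simplest type}. Since quadratic forms can be diagonalised, every commensurability class in Theorem \ref{teo:eta} arises in this way.

Bergeron, Haglund and Wise showed that $\Gamma_0$ is virtually a quasi-convex subgroup of a right-angled Coxeter group. Combined with the work of Haglund \cite{Hag}, this gives the following.

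\begin{teo}[Bergeron, Haglund, Wise \cite{BHW}]\label{teo:BHW}
There is a finite-index subgroup $\Gamma<\Gamma_0$ such that every convex cocompact subgroup of $\Gamma$ is a retract of a finite-index subgroup of $\Gamma$.
\end{teo}

This property is inherited by the finite-index subgroups of $\Gamma$. We can thus suppose that $\Gamma$ is torsion-free, orientation-preserving, and normal in $\Gamma_0$.

A subspace $\bH\subset\matH^n$ of positive dimension is \emph{rational} if its linear span is defined over $F$. In that case, we denote by $\Gamma_\bH$ the group of the elements of $\Gamma$ that fix pointwise the orthogonal complement of this span. The quotient
$$O(\bH)=\bH/\Gamma_\bH$$
is a closed orientable hyperbolic manifold (a circle, if $\bH$ is a line). An inclusion $\bH\subset\bH'$ of rational subspaces induces a totally geodesic immersion $O(\bH)\to O(\bH')$.

\paragraph{Two involutions.}
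The lattice $\Gamma_0$ contains the reflection $\tau$ that changes the sign of $x_{n-1}$. It also contains the involution $\rho$ that changes the signs of
$$x_{p+1},\ldots,x_{2p},x_{n-1}.$$
Since $p+1$ is even, $\rho$ preserves the orientations of $\matH^n$ and $\matH^{n-1}$. It exchanges the two sides of $\matH^{n-2}$ in $\matH^{n-1}$. As $\Gamma$ is normal, $\rho$ induces isometries of $O(\matH^n)$ and $O(\matH^{n-1})$, which we still call $\rho$.

\paragraph{Some subspaces.}
We will use the rational subspaces
$$\bY=\{x_i=x_{p+i}\mbox{ for }1\leq i\leq p\}\cap\matH^{n-1},\qquad\bA=\bY\cap\matH^{n-2},$$
of dimension $p+1$ and $p$. The subspace $\bY$ is orthogonal to $\matH^{n-2}$, while $\bA$ and $\rho(\bA)$ meet transversely in $\matH^{n-2}$ at a single point. We will also use three hyperplanes through $\matH^{n-2}$:
$$\bT_1=\{x_{n-1}=x_n\},\qquad\bT_2=\{x_{n-1}=0\},\qquad\bT_3=\{x_{n-1}=-x_n\}.$$
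We fix $\theta\in(0,\pi/3]$ smaller than every angle between a vector tangent to $\bA$ and one tangent to $\rho(\bA)$ at their common point, and smaller than the angles between the four hyperplanes $\matH^{n-1},\bT_1,\bT_2,\bT_3$. We set $\lambda=\sin(\theta/2)\leq1/2$.

\subsection{Embedding a book}

\begin{defn}
A \emph{book} in $O(\bH)$ is a connected space $Z$ with a map $Z\to O(\bH)$, subject to the following conditions.
\begin{itemize}
\item The space $Z$ is the union of finitely many embedded, closed, connected hyperbolic manifolds, called \emph{pages}. These are glued isometrically along pairwise disjoint, closed, connected, totally geodesic proper submanifolds (possibly points), called \emph{bindings}.
\item The map is a totally geodesic isometric immersion on each page.
\item Two unit vectors at a point of a binding, normal to it and tangent to distinct pages, are sent to vectors that form an angle of at least $\theta$.
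\end{itemize}
The book is \emph{$L$-sparse} if, in the universal cover of each page, distinct lifts of bindings are at distance at least $L$.
\end{defn}

A single page without bindings is $L$-sparse for every $L$. In general, $Z$ is a graph of spaces. Its universal cover $\widetilde Z$ consists of hyperbolic spaces glued along subspaces in a tree-like pattern, and is therefore contractible. We give $\widetilde Z$ its path metric. The next lemma is a standard combination argument, compare \cite{BC}.

\begin{lemma}\label{lemma:combination}
There is $L_0>0$, depending only on $\theta$, such that for every $L_0$-sparse book the lifted map $\widetilde Z\to\bH$ multiplies distances by a factor between $\lambda$ and $1$.
\end{lemma}

\begin{proof}
The map does not increase distances. A shortest path in $\widetilde Z$, of length $\ell$, is sent to a piecewise geodesic with vertices $y_0,\ldots,y_{j+1}$, which breaks when the path crosses a binding and changes page. All the segments but the first and the last join distinct lifts of bindings, so they have length at least $L_0$.

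Consider the two unit vectors at a break point that point along the adjacent segments. By the first variation formula, their components tangent to the binding are opposite. Their normal components form an angle of at least $\theta$, and hence so do the vectors themselves. If $j\leq1$, comparison with a Euclidean triangle now gives $d(y_0,y_{j+1})\geq\lambda\ell$.

Suppose that $j\geq2$. The bound on the angles gives a constant $c=c(\theta)$ that bounds all the Gromov products $(y_{i-1}|y_{i+1})_{y_i}$. Let $\delta>0$ be a hyperbolicity constant for the four-point inequality in hyperbolic space, and set $L_0=8(c+\delta)$. We claim that
$$(y_0|y_{i+1})_{y_i}\leq c+\delta\qquad\mbox{for }1\leq i\leq j.$$
This is true for $i=1$. For $i\geq2$ we have by induction
$$(y_0|y_{i-1})_{y_i}=d(y_{i-1},y_i)-(y_0|y_i)_{y_{i-1}}>c+\delta,$$
and the claim follows from
$$c\geq(y_{i-1}|y_{i+1})_{y_i}\geq\min\big\{(y_0|y_{i-1})_{y_i},(y_0|y_{i+1})_{y_i}\big\}-\delta.$$
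Summing over $i$, we get $d(y_0,y_{j+1})\geq\ell-2j(c+\delta)$. This is at least $\ell/2$, because $\ell\geq(j-1)L_0\geq4j(c+\delta)$.
\end{proof}

We now pass from immersions to embeddings, by the separability argument of Scott \cite{Scott}.

\begin{prop}\label{prop:embedding}
Let $Z$ be an $L$-sparse book in $O(\bH)$, with $L\geq L_0$. Then $Z$ lifts to an embedding in a finite connected cover $M$ of $O(\bH)$, such that:
\begin{enumerate}
\item the map $H_*(Z)\to H_*(M)$ is injective;
\item any two disjoint lifts of pages to the universal cover of $M$ are at distance at least $\lambda L$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lemma:combination}, we can regard $\widetilde Z$ as a subset of $\bH$, and $H=\pi_1(Z)$ as a convex cocompact subgroup of $\Gamma_\bH$. By Theorem \ref{teo:BHW}, some finite-index subgroup $V_0<\Gamma_\bH$ retracts onto $H$. A retract of a residually finite group is separable, so $H$ is an intersection of finite-index subgroups of $V_0$.

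Since $Z$ is compact, the elements $\gamma\in V_0\setminus H$ with $d(\gamma\widetilde Z,\widetilde Z)\leq L$ form finitely many double cosets of $H$. Pick a finite-index subgroup $V<V_0$ that contains $H$ and avoids them. Then $Z$ embeds in $M=\bH/V$. As $Z$ is aspherical, the retraction $V\to H$ is induced by a left homotopy inverse of the inclusion $Z\to M$. This proves (1).

Distinct $V$-translates of $\widetilde Z$ are more than $L$ apart. Inside $\widetilde Z$, a path between two disjoint lifts of pages must cross some lift of a page from one lifted binding to another, so it has length at least $L$. Thus (2) follows from Lemma \ref{lemma:combination}.
\end{proof}

\section{Manifolds with prescribed $\eta$-invariant}\label{sec:eta}

Our goal here is to associate a closed hyperbolic $(n-1)$-manifold $\calS_\pi$ to a permutation $\pi$, and to choose $\pi$ so that $\eta(\calS_\pi)$ is a given integer.

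\subsection{The block $\calN$}\label{sec:block}

We build $\calN$ with three applications of Proposition \ref{prop:embedding}.

\paragraph{Two cycles that meet once.}
By residual finiteness, $O(\bA)$ has a finite connected cover $\alpha=\bA/A$ whose systole is at least $L_0/\lambda^2$. Let $\beta=\rho(\bA)/\rho A\rho$, and note that $\rho$ induces an isometry $\beta\to\alpha$. Glue $\alpha$ and $\beta$ at the image of the point $\bA\cap\rho(\bA)$. The result is an $(L_0/\lambda^2)$-sparse book in $O(\matH^{n-2})$, which we embed in a closed connected orientable manifold
$$B=\matH^{n-2}/\Lambda.$$
Distinct lifts of $\alpha$ to $\matH^{n-2}$ are at distance at least $L_0/\lambda$, and the same holds for $\beta$. The submanifolds $\alpha$ and $\beta$ meet transversely at one point, and have odd dimension $p$. Therefore
\begin{equation}\label{eq:alphabeta}
\alpha\cdot\beta=\pm1,\qquad\alpha\cdot\alpha=\beta\cdot\beta=0.
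\end{equation}
In particular, their classes in $H_p(B)$ are linearly independent. (Pairs of intersecting geodesic cycles of this kind were used by Millson and Raghunathan \cite{MiRa}.)

\paragraph{A relation between them.}
Consider now $\alpha$ as a book with one page in $O(\bY)$. We embed it in a closed orientable $(p+1)$-manifold $Y_0$, so that its lifts to $\bY$ are at distance at least $L_0/\lambda$. It is a hypersurface, co-oriented by the coordinate $x_{n-1}$. It does not separate $Y_0$, because its homology class is non-zero.

Let $Y$ be the double cover of $Y_0$ obtained from two copies of $Y_0$ cut along $\alpha$. The hypersurface $\alpha$ has two lifts $\alpha_1$ and $\alpha_2$, which divide $Y$ into two connected halves. We call $Y^+$ the half on the positive side of $\alpha_1$, and hence on the negative side of $\alpha_2$.

Take two copies $B_1$ and $B_2$ of $B$. We glue $B_1$ to $Y$ by identifying $\alpha$ with $\alpha_1$, and $B_2$ to $Y$ by identifying $\beta$ with $\alpha_2$ through $\rho$. We map $Y$ and $B_1$ to $O(\matH^{n-1})$ by their natural immersions, and $B_2$ by the natural immersion followed by $\rho$. This makes
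$$Z=B_1\cup Y\cup B_2$$
an $(L_0/\lambda)$-sparse book. We embed it in a closed oriented $(n-1)$-manifold $S$. The lifts of $B_1$ and $B_2$ to $\matH^{n-1}$ are then at distance at least $L_0$ from each other.

By construction, a tubular neighbourhood of each $B_j$ in $S$ is identified with one of $B$ in $\matH^{n-1}/\Lambda$. By the properties of $\rho$, both identifications preserve the orientation, and in both of them $Y^+$ lies on the side $x_{n-1}\geq0$.

\begin{defn}
The \emph{block} $\calN$ is the manifold obtained by cutting $S$ along $B_1$ and $B_2$. It has four boundary components, all identified with $B$. We keep the names $B_1,B_2$ for the two that meet $Y^+$, and call $B_1',B_2'$ the other two.
\end{defn}

By what we have just said, $B_1$ and $B_2$ induce the same boundary orientation on $B$. We orient $Y^+$, $\alpha$ and $\beta$ so that $\partial Y^+$ consists of $\alpha\subset B_1$ and $-\beta\subset B_2$.

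\begin{lemma}\label{lemma:block}
The block $\calN$ is connected, and the kernel of the map
$$H_p(B_1)\oplus H_p(B_2)\longrightarrow H_p(\calN)$$
is the line spanned by $(\alpha,-\beta)$.
\end{lemma}

\begin{proof}
We use the Mayer--Vietoris sequence of $Z=(B_1\sqcup B_2)\cup Y$, where the intersection is $\alpha_1\sqcup\alpha_2$. Since $p<2p$, the fundamental classes of $B_1$ and $B_2$ are independent in $Z$, and hence in $S$ by Proposition \ref{prop:embedding}. Thus $B_1\cup B_2$ does not separate $S$.

A class in the kernel vanishes in $S$, and therefore in $Z$. So it comes from the kernel of $H_p(\alpha_1\sqcup\alpha_2)\to H_p(Y)$, which is spanned by $\partial Y^+$. Conversely, $\partial Y^+$ bounds in $\calN$.
\end{proof}

\subsection{The manifolds $\calS_\pi$}

Let $E$ be a finite set, and $\pi$ a permutation of $P=E\times\{1,2\}$. For each $e\in E$, take a copy $\calN_e$ of the block, and a copy $\overline\calN_e$ with the opposite orientation. For $u=(e,j)\in P$, we denote by $B_u\subset\calN_e$ and $\overline B_u\subset\overline\calN_e$ the two copies of $B_j$.

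\begin{defn}\label{def:Spi}
The manifold $\calS_\pi$ is obtained from these blocks by gluing:
\begin{itemize}
\item $\calN_e$ to $\overline\calN_e$ through the identity of $B_1'\cup B_2'$, for every $e\in E$;
\item $B_u$ to $\overline B_{\pi(u)}$ through the identity of $B$, for every $u\in P$.
\end{itemize}
\end{defn}

This is a closed oriented hyperbolic manifold. Since $\rho$ and $\tau$ belong to $\Gamma_0$, its holonomy lies in the stabiliser of $\matH^{n-1}$ in $\Gamma_0$. Its components are thus in the commensurability class chosen in Section \ref{sec:lattice}. If $\pi$ is the identity, we get $|E|$ copies of the double $\calD=\calN\cup\overline\calN$ of the block.

It is convenient to encode $\pi$ in a directed graph. The vertices are the cycles of $\pi$, and each $e\in E$ is an edge, which goes from the cycle containing $(e,1)$ to the cycle containing $(e,2)$. So $P$ is the set of half-edges, and $\pi$ is a cyclic order on the half-edges at each vertex. If the graph is connected, then so is $\calS_\pi$.

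\begin{defn}\label{def:graph}
Given an integer $m\geq0$ and an even integer $r>m$, consider a directed path $v_1\to v_2\to\cdots\to v_r$. Add two loops $e_i,f_i$ at $v_i$ for each $i\leq m$, and one loop at $v_r$. For $i\leq m$, order the half-edges at $v_i$ as
$$(e_i,1),\ (e_i,2),\ (f_i,1),\ (f_i,2),$$
followed by those of the path. Choose any cyclic order at the other vertices. We call $\pi(m,r)$ the resulting permutation.
\end{defn}

\begin{rem}\label{rem:parity}
The graph is connected, and has an even number $|E|=r+2m$ of edges. The permutation $\pi(m,r)$ has $r$ cycles on a set of even cardinality, so it is even.
\end{rem}

\subsection{The $\eta$-invariant}

\begin{prop}\label{prop:eta}
We have $\eta(\calS_{\pi(m,r)})=\pm m$.
\end{prop}

The proof occupies the rest of this section. We write $\pi=\pi(m,r)$, and compute the invariant by means of an auxiliary, non-hyperbolic, manifold $\calW$ bounded by $\calS_\pi$.

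\paragraph{The manifold $\calW$.}
Let $\calN^\circ$ be $\calN$ minus an open collar of its boundary, of small width $\varepsilon$. The manifold $\calS_\pi$ is the union of $2|E|$ copies of $\calN^\circ$ and of some necks $B\times[-\varepsilon,\varepsilon]$, each with the metric $\cosh^2(t)\,g_B+dt^2$.

For each edge $e$ take a copy of $\calN^\circ\times[0,1]$. We identify its top $\calN^\circ\times\{1\}$ with the copy of $\calN^\circ$ in $\calN_e$, and its bottom with the copy in $\overline\calN_e$. Its remaining four faces are products $B\times[0,1]$, to which we attach pieces of the form $B\times\Sigma$, where $\Sigma$ is a polygon.
\begin{itemize}
\item For a vertex $v=(u_1\ldots u_\ell)$ we take a polygon $\Sigma_v$ with $2\ell$ sides. Going counterclockwise, we label every second side with $u_1,\ldots,u_\ell$ and parametrise it by $[0,1]$. The other sides are \emph{free}. We glue the face of $B\times\Sigma_v$ over the side $u$ to the face $B_u\times[0,1]$.
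\item For each face $B_j'\times[0,1]$ we take a bigon $\Sigma$. We glue $B\times\Sigma$ to that face along one side of the bigon, and leave the other side free.
\end{itemize}
The result is a compact $n$-manifold $\calW$. It is orientable, because $B_1$ and $B_2$ induce the same orientation on $B$. The faces over the free sides are the necks of $\calS_\pi$, so we can orient $\calW$ in such a way that $\partial\calW=\calS_\pi$.

\paragraph{A metric on $\calW$.}
We give each $\calN^\circ\times[0,1]$ the product metric. On each $B\times\Sigma$ we use a warped product $\varphi^2g_B+h$. Near every side of $\Sigma$ we take $h=dt^2+ds^2$ and $\varphi=\cosh t$, where $t$ is the collar coordinate of the adjacent blocks. This coordinate runs along the free sides and is transverse to the other ones, and the prescriptions agree at the corners. We extend the metric $h$ and the positive function $\varphi$ arbitrarily to the rest of $\Sigma$. We get a smooth metric on $\calW$, which near the boundary is the product of the hyperbolic metric of $\calS_\pi$ with an interval.

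On $\calN^\circ\times[0,1]$, the Pontryagin forms are pulled back from $\calN^\circ$. On $B\times\Sigma$, the metric is conformal to the product $g_B+\varphi^{-2}h$. The Pontryagin forms are conformal invariants \cite{CS}, so here they are pulled back from $B$. In both cases, the Hirzebruch $L$-form vanishes in degree $n$. The Atiyah--Patodi--Singer formula $\sigma(\calW)=\int_\calW L-\eta(\partial\calW)$ then gives
\begin{equation}\label{eq:W}
\eta(\calS_\pi)=-\sigma(\calW).
\end{equation}

\paragraph{The middle homology.}
Let $U\subset\calW$ be the union of the pieces $B\times\Sigma_v$, and $V$ the union of all the other pieces. Up to homotopy, $U$ is one copy of $B$ for each vertex, $V$ is one copy of $\calN$ for each edge, and $U\cap V$ is one copy of $B$ for each half-edge. Since $2k=p+1$, we have an exact sequence
$$H_{2k}(U)\oplus H_{2k}(V)\longrightarrow H_{2k}(\calW)\stackrel\partial\longrightarrow H_p(U\cap V)\longrightarrow H_p(U)\oplus H_p(V).$$
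Both $U$ and $V$ deformation retract onto subsets of $\partial\calW$. Therefore $\ker\partial$ lies in the radical of the intersection form.

By Lemma \ref{lemma:block}, a class in $H_p(U\cap V)$ vanishes in $V$ precisely when it equals $w_e(\alpha,-\beta)$ on the two halves of each edge $e$, for some weights $w_e\in\matR$. Since $\alpha$ and $\beta$ are independent, it also vanishes in $U$ if and only if, at every vertex, the outgoing weights and the incoming weights both add up to zero.

Let $s_i$ be the total weight of the loops at $v_i$, and $t_i$ the weight of the edge $v_i\to v_{i+1}$, with $t_0=t_r=0$. The conditions read
$$s_i+t_i=0=s_i+t_{i-1}\qquad\mbox{for }1\leq i\leq r,$$
and they amount to $s_i=t_i=0$ for all $i$. Hence the image of $\partial$ has dimension $m$. Its $i$-th basis element has weight $1$ on $e_i$, weight $-1$ on $f_i$, and weight $0$ elsewhere.

\paragraph{The intersection form.}
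Fix $i\leq m$. In the polygon $\Sigma_{v_i}$, let $\xi$ be an arc joining the midpoints of the sides $(e_i,1)$ and $(f_i,1)$, and let $\zeta$ be an arc joining the midpoints of $(e_i,2)$ and $(f_i,2)$. By our choice of the cyclic order, $\xi\cdot\zeta=\pm1$.

Denote by $Y_e$ the copy of $(Y^+\cap\calN^\circ)\times\{1/2\}$ in the piece of the edge $e$. Since $Y^+$ is orthogonal to $\partial\calN$, the boundary of $Y_e$ consists of $\alpha$ and $-\beta$, lying over the midpoints of the sides $(e,1)$ and $(e,2)$. With suitable orientations on the two arcs,
$$c_i=Y_{e_i}-Y_{f_i}+\alpha\times\xi+\beta\times\zeta$$
is therefore a cycle. Up to sign, its image under $\partial$ is the $i$-th basis element above.

Let $c_i'$ be the homologous cycle defined with $1/3$ in place of $1/2$, and let $\xi',\zeta'$ be its arcs. The cycles $c_i$ and $c_i'$ meet only in the interior of $B\times\Sigma_{v_i}$. There, the intersection number of two products is, up to sign, the product of the intersection numbers of the factors. By \eqref{eq:alphabeta}, only the mixed terms contribute:
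$$c_i\cdot c_i'=(\alpha\times\xi)\cdot(\beta\times\zeta')+(\beta\times\zeta)\cdot(\alpha\times\xi').$$
The endpoints of $\xi,\xi'$ lie on different sides from those of $\zeta,\zeta'$, so we can drop the primes on the right. The two terms are then equal, because the chains have even dimension $2k$. We obtain
$$c_i\cdot c_i=\pm2\,(\alpha\cdot\beta)(\xi\cdot\zeta)=\pm2.$$

\paragraph{End of the proof.}
The cycles $c_1,\ldots,c_m$ are pairwise disjoint, and they span $H_{2k}(\calW)$ modulo the radical. The sign of $c_i\cdot c_i$ depends only on the oriented pieces and on the cyclic order of the four half-edges involved, which are the same for all $i$. Thus $\sigma(\calW)=\pm m$, and Proposition \ref{prop:eta} follows from \eqref{eq:W}.\hfill$\square$

\section{Geometric boundaries}\label{sec:bounding}

It remains to replace $\calW$ with a hyperbolic manifold. We first put the double $\calD$ of the block in a closed $n$-manifold, together with some more hypersurfaces, and then we cut and paste.

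\subsection{The manifold $\calM$}

\begin{lemma}\label{lemma:double}
The map $\calN\to O(\matH^{n-1})$ extends to a covering $\calD\to O(\matH^{n-1})$. The lifts of $B_1$ and $B_2$ to the universal cover of $\calD$ are at distance at least $L_0$ from each other.
\end{lemma}

\begin{proof}
The universal cover $\widetilde\calN$ is a region of $\matH^{n-1}$ bounded by hyperplanes at distance at least $L_0$ from each other. The universal cover of $\calD$ is tessellated by copies of it, and this proves the second assertion.

Each boundary hyperplane of $\widetilde\calN$ is of the form $\gamma(\matH^{n-2})$ with $\gamma\in\Gamma_{\matH^{n-1}}$, since $\rho$ preserves $\matH^{n-2}$. The corresponding reflection $\gamma\tau\gamma^{-1}$ lies in the coset $\Gamma\tau$, because $\Gamma$ is normal in $\Gamma_0$. So the group generated by these reflections and by $\pi_1(\calN)$ is contained in $\Gamma\cup\Gamma\tau$, and it fixes the last basis vector. Its orientation-preserving subgroup is $\pi_1(\calD)$, which is therefore contained in $\Gamma_{\matH^{n-1}}$.
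\end{proof}

For $i=1,2,3$, consider $B$ as a book with one page in $O(\bT_i)$. By Proposition \ref{prop:embedding}, it embeds in a closed $(n-1)$-manifold $T_i$, with lifts at distance at least $L_0$. For $j=1,2$, we glue a copy $T_{i,j}$ of each $T_i$ to $\calD$, by identifying $B\subset T_i$ with $B_j\subset\calD$. We map $\calD$ and $T_{i,1}$ to $O(\matH^n)$ by their natural immersions, and $T_{i,2}$ by the natural immersion followed by $\rho$. This gives an $L_0$-sparse book $Z'$ with seven pages and two bindings.

\begin{defn}
We call $\calM$ a closed oriented hyperbolic $n$-manifold in which $Z'$ embeds, as provided by Proposition \ref{prop:embedding}.
\end{defn}

Note that $\calM$ depends only on the form $q$ and on the choices made for the building blocks, and not on $m$ or $r$. The hypersurface $\calD$ has an \emph{upper} side $x_n>0$ and a \emph{lower} side $x_n<0$. The involution $\rho$ preserves $x_n$ and the orientation. Hence the book looks the same, orientations included, around $B_1$ and around $B_2$: see Figure \ref{fig:book}.

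\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=1.1]
\draw[very thick] (-2,0)--(2,0);
\draw (-1.3,-1.3)--(1.3,1.3) node[above right]{$T_{1,j}$};
\draw (0,-1.7)--(0,1.7) node[above]{$T_{2,j}$};
\draw (1.3,-1.3)--(-1.3,1.3) node[above left]{$T_{3,j}$};
\node[right] at (2,0) {$\calN$};
\node[left] at (-2,0) {$\overline\calN$};
\draw[->,dashed] (10:1) arc (10:170:1);
\draw[->,dashed] (-10:1) arc (-10:-170:1);
\fill (0,0) circle (2pt);
\end{tikzpicture}
\caption{A disc normal to the binding $B_j$ in $\calM$. The thick line is $\calD$. The upper and lower paths from $\calN$ to $\overline\calN$ cross each of the other three pages in the same direction, but they meet these pages in opposite orders.}\label{fig:book}
\end{figure}

\subsection{Cutting and pasting}

\begin{prop}\label{prop:cobordism}
Let $\pi$ be an even permutation of $P=E\times\{1,2\}$. There is a compact oriented hyperbolic $n$-manifold of volume $|E|\cdot\Vol(\calM)$ whose boundary consists of $\calS_\pi$ and of $|E|$ copies of $\calD$.
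\end{prop}

\begin{proof}
Every even permutation is a commutator in the symmetric group \cite{Ore}. We write $\pi=\pi_2^{-1}\pi_1^{-1}\pi_2\pi_1$ and set $\pi_3=\pi_2^{-1}\pi_1^{-1}$, so that
\begin{equation}\label{eq:commutator}
\pi_3\pi_2\pi_1=\pi,\qquad\pi_1\pi_2\pi_3=\mathrm{id}.
\end{equation}

Take a copy of $\calM$ for each $e\in E$, and cut it along the whole book $Z'$. We get a hyperbolic manifold with corners, which has eight wedges along $B$ for each $u=(e,j)\in P$. Each page $T_{i,j}$ is two-sided, and gives rise to two faces, both identified with $T_i$ cut along $B$. We call $K_{i,u}$ the face on the side of $T_{i,j}$ that contains $\calN$ in Figure \ref{fig:book}, and $\overline K_{i,u}$ the other one.

For all $i$ and $u$, we glue $K_{i,u}$ to $\overline K_{i,\pi_i(u)}$ through the identity of $T_i$. These maps reverse the boundary orientations, because they would do so for $\pi_i=\mathrm{id}$ and the oriented picture does not depend on $u$.

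Start from the upper wedge at $u$ adjacent to $\calN$, and follow the upper path of the figure. We pass through wedges at
$$u,\qquad\pi_1(u),\qquad\pi_2\pi_1(u),\qquad\pi_3\pi_2\pi_1(u),$$
and the last one is adjacent to $\overline\calN$. They occupy the four upper positions of the figure, so together they form a straight angle. The lower wedges behave in the same way, except that we end at $\pi_1\pi_2\pi_3(u)$.

All the corners have thus disappeared, and we have an oriented hyperbolic manifold with totally geodesic boundary. Comparing with Definition \ref{def:Spi}, we see that its upper faces form $\calS_{\pi_3\pi_2\pi_1}$ and its lower faces form $\calS_{\pi_1\pi_2\pi_3}$. We conclude by \eqref{eq:commutator}.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorems \ref{teo:eta} and \ref{teo:signature}]
Let $m\geq0$, let $r>m$ be even, and put $\pi=\pi(m,r)$. By Remark \ref{rem:parity}, the manifold $\calS_\pi$ is connected, Proposition \ref{prop:cobordism} applies, and the number $|E|$ of boundary copies of $\calD$ is even. We glue these copies in pairs. This can be done coherently with the orientation, since the double $\calD$ has an orientation-reversing isometry. Let $\calX$ be the connected component of the result that contains $\calS_\pi$. Then
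$$\partial\calX=\calS_\pi,\qquad\Vol(\calX)\leq(r+2m)\Vol(\calM).$$

By Proposition \ref{prop:eta} and \eqref{eq:LR}, we have $|\sigma(\calX)|=|\eta(\calS_\pi)|=m$. The two orientations of $\calX$ give the two signs. Choosing $r\in\{m+1,m+2\}$, we get Theorem \ref{teo:signature} with $C=3\Vol(\calM)$.

Finally, $\calS_\pi$ lies in the commensurability class fixed in Section \ref{sec:lattice}, and has volume $2(r+2m)\Vol(\calN)$. As $r$ varies we thus get infinitely many distinct manifolds, and Theorem \ref{teo:eta} follows.
\end{proof}

\end{document}
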